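\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\LL{{\mathcal L}}
\newcommand\MM{{\mathbf M}}
\newcommand\eps{\varepsilon}
\newtheorem{thm}{THEOREM}
\newtheorem{lem}{LEMMA}
\newtheorem{cor}{COROLLARY}

\begin{document}

\title{\bf Self-Avoiding Walk in a Wide Tube\\ above Four Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the nearest-neighbor, strictly self-avoiding walk in a tube of width $L$ in $\Z^d$, $d\geq5$, letting first the length of the walk and then $L$ tend to infinity. We prove that the extension per step is asymptotic to a constant times $L^{-(d-1)/3}$, so that Flory's prediction for the exponent is exact. The constant is that of the one-dimensional Edwards model, with a coupling determined by the second virial coefficient of the walk and by the Dirichlet ground state of the cross-section. We also find the density profile across the tube and the asymptotics of the connective constant, both for hard walls and for periodic boundary conditions.
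\end{abstract}

\section{Introduction}

A long polymer in a pore stretches out along the axis, and it is a classical problem to say by how much. For the self-avoiding walk, the qualitative picture is well understood. In a tube of fixed width $L$ the walk has a positive speed \cite{AJ}, and the connective constant of the tube tends to that of $\Z^d$ as $L\to\infty$, see \cite{HW} and \cite[Sect.~8.2]{MS}. The dependence of the speed on $L$ was found in \cite{HHKweak} for a simplified model, in which the transverse coordinate is drawn afresh at every step. For the nearest-neighbor walk, to our knowledge, not even its order of magnitude has been established in any dimension $d\geq3$. In this paper we find the exact asymptotics for all $d\geq5$.

There are two traditional predictions. The scaling theory of Daoud and de Gennes \cite{DdG} gives a speed $L^{1-1/\nu}$ and a free energy per step $L^{-1/\nu}$, where $\nu$ is the size exponent of the unconfined walk. Flory's argument minimizes $R^2/n+n^2/(RL^{d-1})$ over the extension $R$ of an $n$-step walk, and gives the speed $L^{-(d-1)/3}$. For $d\geq5$ one has $\nu=1/2$ \cite{HS1,HS2}, and the two speeds disagree. Flory's exponent is the one that appears in Br\'ezin's theory of finite-size scaling above four dimensions \cite{Br}. For thin chains in three-dimensional channels, Werner and Mehlig \cite{WM} refined Flory's prediction by a non-rigorous mapping to a weakly self-repelling walk on the line. Our formula (\ref{kappa}) for the effective coupling has the form they proposed.

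The limiting object is the Edwards model. Let $B$ be a standard Brownian motion on $\R$ with local times $\LL_T(x)$. Each path is given the weight $e^{-H_T}$, where
\[
H_T=\int_0^T\!\!\int_0^T\delta(B_s-B_t)\,ds\,dt=\int_\R \LL_T(x)^2\,dx\,.
\]
By results of van der Hofstad, den Hollander and K\"onig \cite[Thms.~1.1--1.3]{HHKld}, the limit
\begin{equation}\label{edw}
\Theta(h)=\lim_{T\to\infty}\frac1T\log E\big[e^{-H_T+h|B_T|}\big]
\end{equation}
exists and is analytic near $h=0$, with $\Theta(0)=-a^*$ and $\Theta'(0)=b^*$. The positive constants $a^*\approx2.19$ and $b^*\approx1.11$ are the free energy and the speed of the model.

We shall show that self-avoidance in a wide tube acts on two separate scales. Intersections within about $L^2$ steps produce the local structure of the unconfined walk, and the transverse motion relaxes to the ground state of the cross-section. The remaining intersections are rare. They first matter after about $L^{2(d-1)/3}\gg L^2$ steps, and their effect is that of a $\delta$-interaction for the axial coordinate.

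We note that on a high-dimensional torus, self-avoiding walks have been compared with their counterparts on $\Z^d$ up to the length at which they begin to feel the finite volume \cite{MiS,Liu}. The present problem lies beyond the corresponding length, since the walk is infinitely long before $L$ becomes large. To interchange the limits we adapt the method of \cite{HHKweak} of cutting the path into long pieces. In that work, and in the Poisson approximation of Aldous \cite{Al} that it uses, the underlying walk has independent steps. Here it is itself strongly interacting, and the strength of the $\delta$-interaction cannot be read off from the bare interaction.

\section{Main Results}

Fix $d\geq5$. Let $c_n$ be the number of $n$-step self-avoiding walks on $\Z^d$ from the origin, $\PP_n$ the uniform measure on them, and $\mu=\lim c_n^{1/n}$. Two further constants of the unconfined walk will enter. The first is the variance per step and coordinate, $\sigma^2=\lim \EE_n|\omega_n|^2/(dn)\in(0,\infty)$, see \cite{HS1}. The second is
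\begin{equation}\label{defg}
g=\lim_{n\to\infty}\frac1{n^2}\sum_{x\in\Z^d}\PP_n\otimes\PP_n\big(\omega\cap(\omega'+x)\neq\emptyset\big)\,.
\end{equation}
The sum is twice the second virial coefficient. We show in Lemma~\ref{virial} that the limit exists and lies in $(0,\infty)$.

Write $x=(z,y)$, with $z\in\Z$ the axial coordinate. For an integer $L$, the tube is $\Lambda_L=\Z\times\Omega_L$, and we allow two kinds of cross-section. In the case of {\it hard walls}, $\Omega\subset\R^{d-1}$ is a bounded, connected, open set with Lipschitz boundary, and $\Omega_L=L\Omega\cap\Z^{d-1}$. In the {\it periodic} case, $\Omega=(\R/\Z)^{d-1}$, $L$ is even, and $\Omega_L=(\Z/L\Z)^{d-1}$. Let $e_0$ be the lowest eigenvalue of $-\frac12\Delta$ on $\Omega$, with Dirichlet conditions in the first case, and let $\Phi>0$ be the $L^2$-normalized eigenfunction. The effective coupling is
\begin{equation}\label{kappa}
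\kappa_L=\frac{g}{2\sigma L^{d-1}}\int_\Omega\Phi^4\,.
\end{equation}

Let $c_n^L$ be the number of $n$-step self-avoiding walks in $\Lambda_L$ that start in $\{0\}\times\Omega_L$, and let $\PP^L_n$ be the uniform measure on them. By submultiplicativity, $\mu_L=\lim_n(c_n^L)^{1/n}$ exists, and $c_n^L\geq\mu_L^n$. Our first result concerns the free energy of confinement, $\log(\mu/\mu_L)$.

\begin{thm}\label{thm1}
As $L\to\infty$,
\begin{align*}
{\rm(a)}\qquad&\log(\mu/\mu_L)\sim\sigma^2e_0\,L^{-2}&&\text{for hard walls,}\\
{\rm(b)}\qquad&\log(\mu/\mu_L)\sim a^*\Big(\frac g{2\sigma}\Big)^{2/3}L^{-2(d-1)/3}&&\text{in the periodic case.}
\end{align*}
\end{thm}

Our main result describes a typical long walk $\omega_t=(z_t,y_t)$, for either kind of cross-section.

\begin{thm}\label{thm2}
Let $v_L=b^*\sigma\kappa_L^{1/3}$, let $\eps>0$, and let $F$ be continuous on $\overline\Omega$. There is a $c>0$ such that, for all large $L$, the probability under $\PP_n^L$ that one of the inequalities
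\[
{\rm(a)}\quad\Big|\frac{|z_n|}{n\,v_L}-1\Big|\leq\eps\,,\qquad\quad
{\rm(b)}\quad\Big|\frac1n\sum_{t=1}^nF(y_t/L)-\int_\Omega F\,\Phi^2\Big|\leq\eps
\]
fails is at most $\exp(-c\,\kappa_L^{2/3}n)$ for all $n\geq n_0(L,\eps,F)$.
\end{thm}

Since $|z_n|\leq n$, part (a) determines the mean extension.

\begin{cor}
As $L\to\infty$, both the lower and the upper limit of $\EE^L_n|z_n|/n$ for $n\to\infty$ are asymptotic to
\[
b^*\Big(\frac{g\sigma^2}2\int_\Omega\Phi^4\Big)^{1/3}L^{-(d-1)/3}\,.
\]
\end{cor}

We add some comments.
\begin{itemize}
\item With hard walls, the scaling theory of \cite{DdG} gives the correct order of the free energy, but not of the extension.

\item Ratios of speeds do not involve $g$ or $\sigma$. For the unit cube $\int\Phi^4=(3/2)^{d-1}$, so replacing periodic conditions by walls multiplies the speed asymptotically by $(3/2)^{(d-1)/3}$.

\item The Edwards free energy is present for hard walls as well. In Section~\ref{sect:tr} we define the growth constant $\widetilde\mu_L$ of walks in $\Lambda_L$ with a memory of order $L^2$. In both cases we shall prove that
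\begin{equation}\label{second}
\log(\widetilde\mu_L/\mu_L)\sim a^*\kappa_L^{2/3}\,.
\end{equation}

\item The only small parameter is $L^{4-d}$. Our method gives no information for $d\leq4$.
\end{itemize}

Section~\ref{sect:free} collects estimates on the unconfined walk. Section~\ref{sect:tr} treats the walk with finite memory, and Section~\ref{sect:po} its remaining intersections. The upper and lower bounds in (\ref{second}) are proved in Sections~\ref{sect:up} and~\ref{sect:low}, which completes Theorem~\ref{thm1}. Theorem~\ref{thm2} is proved in Section~\ref{sect:shape}. The letters $c$ and $C$ denote positive constants that depend neither on $L$ nor on the length of the walk.

\section{Estimates on the Unconfined Walk}\label{sect:free}

In this section a walk is any nearest-neighbor path in $\Z^d$ from the origin. We write $\alpha\beta$ for concatenation, $\omega[s,t]$ for a piece of $\omega$ translated to the origin, and $K(\omega)$ for the indicator that $\omega$ is self-avoiding. If $F$ is a function of one or several walks of prescribed lengths with sum $n$, we put $\langle F\rangle=\mu^{-n}\sum F$. Let $a_n=c_n\mu^{-n}$ and $a_n(x)=a_n\PP_n(\omega_n=x)$. We use the following results of Hara and Slade \cite{HS1,HS2}.

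\begin{itemize}
\item[(H1)] $a_n\to A\in[1,\infty)$. Under $\PP_n$, the path $t\mapsto n^{-1/2}\omega_{nt}$ converges in law in $C([0,1],\R^d)$ to $\sigma$ times a standard Brownian motion.

\item[(H2)] The bubble diagram ${\mathsf B}=\sum_x(\sum_na_n(x))^2$ is less than $2$. Since $A\leq\mathsf B$ by the differential inequality for the susceptibility \cite[Sect.~1.5]{MS}, and $\mu\geq d$, we have $\mu/A>5/2$.

\item[(H3)] The lace expansion converges absolutely with one derivative: $\sum_kk\,\langle|J|\rangle_k<\infty$, where the subscript is the length of the walk.
\end{itemize}
Here $J$ is the usual sum over connected graphs, equal to $1$ on the empty walk. Apart from (H3), all we need about it is the identity \cite[Sect.~5.2]{MS}
\begin{equation}\label{lace}
K(\omega)=\sum_{s,t}K(\omega[0,s])\,J(\omega[s,t])\,K(\omega[t,n])\,.
\end{equation}
It holds for every fixed $0\leq p\leq n$, with the sum running over $s=t=p$ and over $0\leq s<p<t\leq n$.

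Because $1\leq a_n\leq C$, cutting a walk with law $\PP_n$ at a bounded number of fixed times gives pieces whose joint law is at most $C$ times that of independent self-avoiding walks. We refer to this as {\it domination}.

For walks $\alpha,\beta$ let
\[
V_k(\alpha,\beta;x)=\mu^{-k}\#\{\gamma\text{ of length }k:\ \gamma_k=x,\ K(\alpha\gamma\beta)=1\}\,,
\]
and let $V_k(\alpha,\beta)$ be the sum over $x$. The next lemma is a variant of the construction of the infinite self-avoiding walk \cite{La,HS1}. Related mixing properties were proved by coupling in \cite{Ma}.

\begin{lem}\label{mix}
There are functions $r,l$ on walks, with $0\leq r,l\leq CK$, such that
\[
\lim_{k\to\infty}\big\langle\,|V_k(\alpha,\beta)-A^{-1}r(\alpha)l(\beta)|\,\big\rangle=0
\]
uniformly in the lengths of $\alpha$ and $\beta$. On the empty walk, $r=l=A$.
\end{lem}

\begin{proof}
Let $\omega=\alpha\gamma\beta$, let $p$ be the length of $\alpha$, and let $k>2D$. Apply (\ref{lace}) at $p$ and discard the terms with $t-s>D$. Apply it again to the last factor, at time $p+k$, and discard the long intervals once more. This gives
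\begin{equation}\label{double}
K(\omega)\approx\sum K(\omega[0,s])J(\omega[s,t])K(\omega[t,s'])J(\omega[s',t'])K(\omega[t',n])\,,
\end{equation}
where $[s,t]\ni p$ and $[s',t']\ni p+k$ have length at most $D$ and vary independently. In the norm $\langle|\cdot|\rangle$ the error is at most $\eps_D=C\sum_{j>D}j\langle|J|\rangle_j$, which tends to $0$. Summing over $\gamma$, we obtain, with the same total error,
\begin{equation}\label{conv}
V_k(\alpha,\beta;x)\approx\sum_{i,j\leq D}\sum_{u,v}R_{i,u}(\alpha)\,a_{k-i-j}(x-u-v)\,R'_{j,v}(\beta)\,.
\end{equation}
Here $i=t-p$ and $j=p+k-s'$, and $u,v$ are the displacements in these $i$ and $j$ steps. The functions $R_{i,u}$ and $R'_{j,v}$ do not depend on $k$. Their norms have sums bounded uniformly in $D$.

Let $R=\sum R_{i,u}$ and $R'=\sum R'_{j,v}$; both equal $1$ on the empty walk $\emptyset$. By (H1), $V_k(\alpha,\beta)$ is within $\eps_D+o(1)$ of $AR(\alpha)R'(\beta)$ as $k\to\infty$. Hence $V_k(\alpha,\emptyset)$ and $V_k(\emptyset,\beta)$ are uniformly Cauchy. Their limits $r$ and $l$ are within $\eps_D$ of $AR$ and $AR'$, and the lemma follows.
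\end{proof}

The lemma has two immediate consequences. First, under $\PP_n$ the pieces before and after a gap of $k$ steps are, up to $o(1)$ in total variation as $k\to\infty$, independent with laws $\langle\,\cdot\;r\rangle/A$ and $\langle\,\cdot\;l\rangle/A$. We refer to this as {\it mixing}. Second, the law of a fixed number of steps around time $s$ converges as $s,n-s\to\infty$, as was also shown in \cite{Ma}. Indeed, for a fixed walk $\eta$ the number $\mu^{-s-t}\#\{(\alpha,\beta):K(\alpha\eta\beta)=1\}$, with $\alpha,\beta$ of lengths $s,t$, converges in each of $s,t$ uniformly in the other.

Let $q_k(x)=2(2\pi\sigma^2k)^{-d/2}e^{-|x|^2/2\sigma^2k}$ if $x$ has the parity of $k$, and $q_k(x)=0$ otherwise. Let $\widehat\PP_n$ be the measure $\langle\,\cdot\;l\,r\rangle/A$ on $n$-step walks. Note that $\widehat\PP_n\leq C\PP_n$.

\begin{lem}\label{local}
{\rm(a)} $a_n(x)\leq Cn^{-d/2}e^{-c|x|/\sqrt n}$ for $n\geq1$.

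\noindent{\rm(b)} $\big\langle\sum_x|V_k(\alpha,\beta;x)-A^{-1}r(\alpha)l(\beta)q_k(x)|\big\rangle\to0$ as $k\to\infty$, uniformly in the lengths of $\alpha$ and $\beta$.

\noindent{\rm(c)} The mass of $\widehat\PP_n$ tends to $1$, and the invariance principle in {\rm(H1)} holds under $\widehat\PP_n$.
\end{lem}

\begin{proof}
Let $\hat p_n(\theta)=\EE_ne^{i\theta\cdot\omega_n}$, and let $\|\theta\|$ be the distance on the torus $(\R/2\pi\Z)^d$ from $\theta$ to $\{0,(\pi,\dots,\pi)\}$. We first show that
\begin{equation}\label{decay}
\hat p_n(\theta)\to0\quad\text{as}\quad\sqrt n\,\|\theta\|\to\infty\,.
\end{equation}
By parity and compactness we may assume that $\theta\to0$, or that $\theta\to\theta_0$ with $\|\theta_0\|>0$.

Suppose $\theta\to0$. Fix $R$ and split the walk into its first $p=\lfloor R|\theta|^{-2}\rfloor$ steps, a gap of $\lfloor|\theta|^{-1/2}\rfloor$ steps, and the rest. The gap contributes a phase $1+o(1)$. By mixing, the other two pieces are asymptotically independent, and the first has asymptotically the same law as under $\PP_{2p}$. Thus $\limsup|\hat p_n(\theta)|\leq e^{-\sigma^2R/2}$ by (H1), and $R$ is arbitrary.

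Suppose $\theta\to\theta_0$. There are orthogonal unit steps $e,e'$ with $\theta_0\cdot(e-e')\notin2\pi\Z$. Call $t$ switchable if the $t$-th step is one of $e,e'$ and the walk remains self-avoiding when this step is replaced by the other. Let $n_e$ and $n_{e'}$ count the switchable times of the two kinds. Switching is a bijection, so $\EE_nn_e=\EE_nn_{e'}$ and
\begin{equation}\label{switch}
\EE_n\big[n_e\,e^{i\theta\cdot(\omega_n-e)}\big]=\EE_n\big[n_{e'}\,e^{i\theta\cdot(\omega_n-e')}\big]\,.
\end{equation}
Take independent self-avoiding walks of lengths $t-1$ and $n-t$. The mean number of steps that join them to a self-avoiding walk is $c_n/(c_{t-1}c_{n-t})$, which tends to $\mu/A>2$ as $t,n-t\to\infty$. With probability at least $c$ there are therefore three such steps, and two of these are orthogonal. By lattice symmetry, $\EE_nn_e\geq cn$.

Whether $t$ is switchable is decided by the $D$ steps on either side of it, except with probability $C\sum_{i+j>D}(a_i*a_j)(e)$. This tends to $0$ as $D\to\infty$, by (H2). Mixing then shows that $n_e$ and $n_{e'}$ have variance $o(n^2)$. We may thus replace them by their means in (\ref{switch}), and (\ref{decay}) follows.

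(a) Let $u_n=n^{d/2}\sup_xa_n(x)$. Cut the walk into three nearly equal pieces. Domination gives $\sup_xa_n(x)\leq C\int|\hat p_{n_1}\hat p_{n_2}\hat p_{n_3}|\,d\theta$. On $\{\|\theta\|\geq R/\sqrt n\}$ we use (\ref{decay}) for one factor, and the Schwarz inequality and Plancherel's identity for the others. For $R$ large this yields $u_n\leq CR^d+\frac12\max_{j<n}u_j$, so $u_n$ is bounded.

Next let $m_n=\EE_ne^{h|\omega_n|/\sqrt n}$ and $s=\sqrt{2/3}$. For $n\geq2$, cut the walk into two pieces of lengths $n_i\leq2n/3$. Domination and H\"older's inequality give
\[
m_n\leq C_0\prod_{i=1,2}\Big(e^{hR}+\PP_{n_i}\big(|\omega_{n_i}|>R\sqrt{n_i}\big)^{1-s}\,m_{n_i}^s\Big)\,,\qquad C_0\geq1\,.
\]
By tightness, choose $R\geq1$ so that the last term in each factor is at most $1$ whenever $m_{n_i}\leq9C_0$. Then choose $h>0$ with $e^{hR}\leq2$. By induction, $m_n\leq9C_0$ for all $n$. If $\omega_n=x$, one half of the walk has displacement at least $|x|/2$. We use the exponential moment for this half and the uniform bound for the other, and obtain (a).

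(b) Use (\ref{double}) at the times $\lfloor n/3\rfloor$ and $\lfloor2n/3\rfloor$, with $D=\sqrt n$. It shows that $a_n(\cdot)$ is within $o(1)$ in $\ell^1$ of a function $\tilde a_n$ that is a linear combination, with bounded total weight, of translates of $a_{n_1}*a_{n_2}*a_{n_3}$ with $n_i\geq n/4$. On $\{\|\theta\|\leq R/\sqrt n\}$, the Fourier transform of $\tilde a_n-Aq_n$ tends to $0$ uniformly, by (H1). As in (a), the integral of its modulus over the complement is at most $\eps_Rn^{-d/2}$, with $\eps_R\to0$ as $R\to\infty$. Hence $\tilde a_n-Aq_n=o(n^{-d/2})$ uniformly. Tightness now gives $\|a_n(\cdot)-Aq_n\|_1\to0$. Inserting this into (\ref{conv}), and letting first $k$ and then $D$ tend to infinity, we obtain (b).

(c) Let $\alpha,\gamma,\beta$ have length $n$. By (a), the triples with $K(\alpha\gamma)=K(\gamma\beta)=1$ but $K(\alpha\gamma\beta)=0$ have weight $O(n^{2-d/2})$. By Lemma~\ref{mix}, $\widehat\PP_n$ is therefore within $o(1)$ in total variation of the law of the middle third under $\PP_{3n}$.
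\end{proof}

The bound (a) extends to convolutions of a bounded number of the $a_j$, with $n$ the total length. We will use it in two ways. Let $\omega,\omega'$ be independent walks of length at most $n$, each made of a bounded number of independent self-avoiding pieces. Call $(s,t,s',t')$ a {\it coincidence} if $\omega_s-\omega'_t=\omega_{s'}-\omega'_{t'}$. Then, for fixed $s,t$ and $D\geq1$,
\begin{equation}\label{coin}
\sum_{|s'-s|+|t'-t|\geq D}\PP\big((s,t,s',t')\text{ is a coincidence}\big)\leq CD^{2-d/2}\,.
\end{equation}
Moreover, for $n\leq CL^2$,
\begin{equation}\label{wind}
\sum_{x\in L\Z^d\setminus\{0\}}a_n(x)\leq CL^{-d}\,,
\end{equation}
and the same holds for the convolutions.

Let $\chi(s,t)=1$ if $(s,t)$ is the lexicographically first pair that yields the value $\omega_s-\omega'_t$, and $\chi(s,t)=0$ otherwise. The sum in (\ref{defg}) is the expectation of $\sum_{s,t}\chi(s,t)$.

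\begin{lem}\label{virial}
The limit {\rm(\ref{defg})} exists, and $0<g\leq1$. For any deterministic weights with $|w_n(s,t)|\leq1$,
\[
n^{-2}\sum_{s,t=0}^nw_n(s,t)\big(\chi(s,t)-g\big)\to0\quad\text{in }L^1(\PP_n\otimes\PP_n)\,.
\]
\end{lem}

\begin{proof}
Define $\chi_D\geq\chi$ by comparing only with the pairs that satisfy $|s'-s|+|t'-t|<D$. By (\ref{coin}), $\EE(\chi_D-\chi)\leq CD^{2-d/2}$. The variable $\chi_D(s,t)$ depends only on the steps near $s$ and $t$. Its mean therefore tends to some $g_D$ when $s,t$ are far from $0$ and $n$. By mixing, its covariance with $\chi_D(s',t')$ tends to $0$ when $|s-s'|$ and $|t-t'|$ are both large. This proves the convergence, with $g=\lim_Dg_D$. By the Schwarz inequality, $\sum\chi$ is at least $(n+1)^4$ divided by the number of coincidences. That number has mean at most $Cn^2$, so $g>0$ by Jensen's inequality.
\end{proof}

\section{The Transfer Operator}\label{sect:tr}

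Let $m$ be the even one of the numbers $L^2$ and $L^2+1$, and let $\rho=L^{4-d}$. From now on $o(1)$ refers to $L\to\infty$. A {\it segment} is an $m$-step self-avoiding walk $\omega$ in $\Lambda_L$ that starts at a site with even coordinate sum. Its first and last points are $(z_\mp(\omega),y_\mp(\omega))$. Its {\it shape} is the walk in $\Z^d$ with the same steps, and $r,l$ are evaluated on the shape. A {\it chain} is a sequence of segments, each starting where the previous one ends, such that any two consecutive ones form a self-avoiding walk.

Let $\overline S$ be the set of segments, and $S$ the finite set of their classes modulo even axial translations. We give each element of $S$ the mass $\nu=\mu^{-m}L^{1-d}$, so that the total mass is bounded. Norms and the pairing $(u,v)=\nu\sum_Suv$ refer to this measure.

For $\omega,\omega'\in\overline S$ put $Q(\omega,\omega')=\mu^{-m}$ if $(\omega,\omega')$ is a chain, and $0$ otherwise. We abbreviate
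\[
\zeta=\big(z_-(\omega')-z_+(\omega)\big)/L\,.
\]
Let $G_t$ be the centered Gaussian density on $\R$ with variance $\sigma^2t$, and $P_t$ the kernel of $e^{t\sigma^2\Delta/2}$ on $\Omega$. Since a Lipschitz domain satisfies the exterior cone condition, the set of paths that stay in $\Omega$ is a continuity set for Brownian motion.

\begin{lem}\label{kernel}
For fixed $n\geq2$,
\[
\nu\sum_{\omega\in S,\ \omega'\in\overline S}\Big|Q^n(\omega,\omega')-\frac{2\nu}{L}\,\frac{r(\omega)l(\omega')}A\,G_{n-1}(\zeta)\,P_{n-1}\Big(\frac{y_+(\omega)}L,\frac{y_-(\omega')}L\Big)\Big|\to0\,.
\]
\end{lem}

\begin{proof}
Let $\alpha,\beta$ be the shapes of $\omega,\omega'$, and let $x$ be the end point of $\omega$. Write the intermediate walk of length $(n-1)m$ as $\gamma^1\gamma^2\gamma^3$, where $\gamma^1$ and $\gamma^3$ have length $j=\lfloor\delta m\rfloor$, with $\delta<1/4$.

We first replace the avoidance conditions by $K(\alpha\gamma^1\gamma^2)=K(\gamma^2\gamma^3\beta)=1$. Both the old and the new conditions forbid all intersections in $\Z^d$ at time distance at most $m/2$. By Lemma~\ref{local}(a), and by (\ref{wind}) in the periodic case, the change costs $O(m^2L^{-d})=O(\rho)$.

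Next we replace the condition $x+\gamma^1\gamma^2\gamma^3\subset\Lambda_L$ by $x+\gamma^2\subset\Lambda_L$. By domination and (H1), the cost, averaged over $x$, vanishes in the limit $L\to\infty$ followed by $\delta\to0$.

Given $\gamma^2$, the sums over $\gamma^1$ and $\gamma^3$ now factorize, and Lemma~\ref{local}(b) applies to each. Up to a total error $o(1)$, the weight of the intermediate walks from $x$ to $x'$ is
\[
A^{-1}r(\alpha)l(\beta)\,\widehat\EE_k\big[(q_j*q_j)(x'-x-\gamma^2_k);\ x+\gamma^2\subset\Lambda_L\big]\,,\qquad k=(n-1)m-2j\,,
\]
summed over the lifts of $x'$ in the periodic case. By Lemma~\ref{local}(c), $L^d/2$ times the expectation converges in $L^1$ to the kernel $G_{n-1-2\delta}P_{n-1-2\delta}$ convolved with a $d$-dimensional Gaussian of variance $2\delta\sigma^2$. It remains to let $\delta\to0$.
\end{proof}

Acting on translation invariant functions, $Q$ defines a nonnegative matrix $Q_0$ on $S$. Let $\lambda$ be its spectral radius. Put
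\[
\widetilde\mu_L=\mu\lambda^{1/m},\qquad\lambda_*=e^{-\sigma^2e_0},\qquad\lambda^{-n}Q^n(\omega,\omega')=\frac{2\nu}L\,t_n(\omega,\omega')\,,
\]
where the last equation defines $t_n$. Finally, let
\[
\bar\phi=r\,\Phi(y_+/L)\,,\qquad\bar\psi=(A\lambda_*)^{-1}\,l\,\Phi(y_-/L)\,.
\]

\begin{lem}\label{spec}
We have $\lambda\to\lambda_*$, and $\log\lambda=O(\rho)$ in the periodic case. For large $L$ there are right and left eigenvectors $0\leq\phi,\psi\leq C$ of $Q_0$ for $\lambda$, with $(\psi,\phi)=1$ and $\|\phi-\bar\phi\|_2+\|\psi-\bar\psi\|_2\to0$. For some $h_0>0$, all $0\leq h\leq h_0$ and all $n\geq2$,
\begin{equation}\label{tb}
t_n(\omega,\omega')\leq Cn^{-1/2}e^{Ch^2n-h|\zeta|}\,.
\end{equation}
As $n,L\to\infty$, uniformly in $\omega,\omega'$,
\begin{equation}\label{tl}
t_n(\omega,\omega')=\phi(\omega)\psi(\omega')G_n(\zeta)+o(n^{-1/2})\,.
\end{equation}
\end{lem}

\begin{proof}
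We use Nagaev's spectral method \cite{Na}. Let $M_\theta$ be multiplication by $e^{i\theta(z_+-z_-)/L}$, and let $Q_\theta=M_\theta Q_0$, for $|{\rm Re}\,\theta|\leq\pi L/2$ and $|{\rm Im}\,\theta|\leq h_0$. If $h_0$ is small, Lemma~\ref{local}(a) shows that $\|M_\theta1\|_2\leq C$ and that, for fixed $n\geq2$, the kernel of $Q_0Q_\theta^{n-1}$ with respect to $\nu$ is bounded. Hence $Q_\theta^n$ is analytic in $\theta$ and bounded on $L^2$, uniformly in $L$.

For bounded kernels, convergence in $L^1$ implies convergence in Hilbert--Schmidt norm. Also $\lambda_*^{-t}P_t=\Phi\otimes\Phi+O(e^{-ct})$ uniformly for $t\geq1$. Thus Lemma~\ref{kernel} gives, for fixed $n\geq2$ and uniformly for real $\theta$,
\begin{equation}\label{rank}
\lambda_*^{-n}Q_\theta^n=e^{-(n-1)\sigma^2\theta^2/2}\big(M_\theta\bar\phi\otimes\bar\psi+O(e^{-cn})\big)+o(1)
\end{equation}
in operator norm. By Lemma~\ref{local}(c), $(\bar\psi,M_\theta\bar\phi)\to e^{-\sigma^2\theta^2/2}$ for fixed real $\theta$.

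Take $\theta=0$ and $n$ large. Then $\lambda_*^{-n}Q_0^n$ is a small perturbation of a bounded rank one projection. It has a simple eigenvalue near $1$, its spectral projection $\Pi$ is near $\bar\phi\otimes\bar\psi$, and its norm on the complementary subspace is small. By the Perron--Frobenius theorem the eigenvalue is $(\lambda/\lambda_*)^n$, and $\Pi=\phi\otimes\psi$ with $\phi,\psi\geq0$. As $n$ is arbitrary, we get $\lambda\to\lambda_*$ and the stated convergence of $\phi$ and $\psi$. They are bounded because the kernel of $Q_0^2$ is.

Analytic perturbation theory, applied to a fixed large power, now gives a $\delta>0$ independent of $L$ such that
\[
\lambda^{-n}Q_\theta^n=(\lambda(\theta)/\lambda)^n\,\Pi_\theta+O(e^{-cn})\qquad(n\geq2,\ |\theta|\leq2\delta)\,,
\]
with $\lambda(\theta)$ and $\Pi_\theta$ analytic and uniformly bounded. By reflection of the axis $\lambda(\theta)$ is even, and hence real for real $\theta$. For such $\theta$ it tends to $\lambda_*e^{-\sigma^2\theta^2/2}$, by (\ref{rank}). Vitali's theorem yields
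\[
\log(\lambda(\theta)/\lambda)=-\tfrac12(\sigma^2+o(1))\theta^2+O(|\theta|^4)\,.
\]
For real $|\theta|\geq\delta$, (\ref{rank}) shows that a fixed power of $Q_\theta/\lambda$ has norm at most $1/4$. After decreasing $h_0$, Cauchy's estimate then gives $\|\lambda^{-n}Q_\theta^n\|\leq Ce^{-cn}$ for $|{\rm Re}\,\theta|\geq\delta$ and $n\geq2$.

Let $U_\theta$ be the kernel of $Q_0M_\theta Q_0$. For $n\geq6$, Fourier inversion along any horizontal line in the strip gives
\[
t_n(\omega,\omega')=\frac{\lambda^{-n}}{2\pi}\int e^{-i\theta\zeta}\,\big(U_\theta(\omega,\cdot),\,Q_\theta^{n-4}M_\theta U_\theta(\cdot,\omega')\big)\,d\theta\,.
\]
By Plancherel's identity and Lemma~\ref{local}(a), every entry of $U_\theta$ satisfies $\int|U_\theta|^2d\theta\leq C$. The part with $|{\rm Re}\,\theta|\geq\delta$ is therefore exponentially small in $n$. Choosing ${\rm Im}\,\theta=\pm h$ gives (\ref{tb}), and rescaling real $\theta$ by $\sqrt n$ gives (\ref{tl}). For $2\leq n\leq5$, (\ref{tb}) follows directly from Lemma~\ref{local}(a).

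Consider finally the periodic case. Let $W_N$ be $\mu^{-Nm}$ times the number of chains of $N$ segments from a given site. By (\ref{tb}) and the bounds on $\phi,\psi$, we have $c\leq W_N/\lambda^N\leq C$. By (\ref{wind}), $W_N\geq a_{Nm}-CN\rho$. If the lift of a chain to $\Z^d$ is not self-avoiding, choose intersecting segments $i$ and $j\geq i+2$ with $j-i$ minimal. The segments strictly between them form a self-avoiding walk, and Lemma~\ref{local}(a) gives
\[
W_N\leq a_{Nm}+C\rho\sum_{j\geq i+2}W_{i-1}\,(j-i-1)^{-d/2}\,W_{N-j}\,.
\]
By induction, $\frac12\leq W_N\leq2\sup_na_n$ for $N\leq c/\rho$. Hence $\log\lambda=O(\rho)$.
\end{proof}

\section{The Effective Interaction}\label{sect:po}

The function $\varpi=\nu\phi\psi$ is a probability distribution on $S$. It is the law of a segment in the middle of a long chain. The rate at which two distant segments meet is governed by
\[
\Gamma=2\sum_{\omega\in S,\ \omega'\in\overline S}\varpi(\omega)\varpi(\omega')\,1_{\{\omega\cap\omega'\neq\emptyset\}}\,.
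\]

\begin{lem}\label{gamma}
$\Gamma\sim g\,m^2L^{1-d}\int\Phi^4=2\sigma\kappa_Lm^2$.
\end{lem}

\begin{proof}
At most $(m+1)^2$ translates of a given shape meet a given segment. We may therefore replace $\phi\psi$ by $\bar\phi\bar\psi$, with error $o(m^2L^{1-d})$. Segments with shapes $\gamma,\gamma'$ and even starting points $x,x'$ meet if and only if $x'=x+\gamma_s-\gamma'_t$ for some $s\equiv t$ mod $2$. Each such $x'$ is counted once by $\chi(s,t)$. In the periodic case this overcounts, but by (\ref{wind}) only by $O(m^4L^{-d})=o(m^2)$ on average.

By Lemma~\ref{virial}, the measure $2m^{-2}\sum_{s\equiv t}\chi(s,t)\delta_{(s/m,t/m)}$ converges in probability under $\widehat\PP_m\otimes\widehat\PP_m$ to $g$ times Lebesgue measure on $[0,1]^2$. For a transverse path $w$ on $[0,1]$ let $\Psi(w)=\lambda_*^{-1}\Phi(w_0)\Phi(w_1)1_{\{w\subset\Omega\}}$. With Lemma~\ref{local}(c) we find
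\[
\frac{\Gamma}{m^2L^{1-d}}\to g\int_0^1\!\!\int_0^1ds\,dt\int dy\ E\big[\Psi(y+W-W_s)\big]\,E\big[\Psi(y+W-W_t)\big]\,.
\]
Here $W$ is $\sigma$ times a Brownian motion in $\R^{d-1}$, and we have taken the meeting point $y$ as the integration variable. Since
\begin{equation}\label{profile}
E\big[\Psi(y+W-W_s)\big]=\lambda_*^{-1}(P_s\Phi)(y)\,(P_{1-s}\Phi)(y)=\Phi(y)^2\,,
\end{equation}
the lemma follows.
\end{proof}

We measure time in units of $\tau$ segments, and axial distance in units of $\xi$, where
\[
\tau=\lfloor\kappa_L^{-2/3}/m\rfloor\,,\qquad\xi=\sigma\sqrt{m\tau}\,.
\]
Then $\tau\to\infty$, $\rho\tau^{3/2}\leq C$, and $\tau^2\Gamma/\xi\to2$.

Fix an integer $T$ and let $N=T\tau$. For functions $u,u'\geq0$ on $S$, let ${\bf E}_{u,u'}$ denote the sum over chains $(\omega^0,\dots,\omega^N)$, modulo translation, with the weight
\[
\nu\,u(\omega^0)\,(\lambda\mu^m)^{-N}u'(\omega^N)\,.
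\]
The segment $\omega^0$ serves only as a boundary condition. Let $Z_t$, $0\leq t\leq T$, be the axial displacement of the walk $\omega^1\cdots\omega^N$ after $t\tau m$ steps, divided by $\xi$ and linearly interpolated. A {\it contact} is a pair $(i,j)$ with $1\leq i\leq j-2$ and $\omega^i\cap\omega^j\neq\emptyset$. The walk is self-avoiding if and only if there is no contact.

\begin{lem}\label{poisson}
Let ${\cal D}\subset(0,T]^2$ be a symmetric union of squares $(k-1,k]\times(k'-1,k']$ with integer corners, and let $H_{\cal D}=\iint_{\cal D}\delta(B_s-B_t)\,ds\,dt$. For bounded continuous $f$ on $C[0,T]$, uniformly in $0\leq u,u'\leq1$,
\[
{\bf E}_{u,u'}\big[f(Z);\ \text{no contact in }\tau{\cal D}\big]=(u,\phi)(\psi,u')\,E\big[f(B)e^{-H_{\cal D}}\big]+o(1)\,.
\]
\end{lem}

\begin{proof}
By (\ref{tb}) with $h=h_0/\sqrt n$,
\begin{equation}\label{tb2}
t_n\leq Cn^{-1/2}e^{-h_0|\zeta|/\sqrt n}\,.
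\end{equation}
In particular, all powers of $Q/\lambda$ have bounded row and column sums. Together with Lemma~\ref{local}(a), (\ref{tb2}) also gives ${\bf E}|Z_t-Z_s|^4\leq C|t-s|^2$. Hence $Z$ is tight, and we may assume that $f\geq0$ depends on finitely many times.

By (\ref{tb2}), a contact $(i,j)$ has weight at most $C\rho(j-i)^{-1/2}$. Those with $j-i<\delta\tau$ have total weight $O(\sqrt\delta)$. We discard them, remove $\{|s-t|<\delta\}$ from ${\cal D}$, and let $\delta\to0$ at the end. Let $X$ be the number of remaining contacts in $\tau{\cal D}$. We shall compute its factorial moments.

{\it A bound on several contacts.} Fix $k$ contacts, and group their indices into maximal runs of consecutive integers. For large $L$, every contact joins two different runs. This defines a graph on the runs, with $v$ vertices and $p\leq v/2$ components. Call the earliest run of each component its root. Let $n_a\geq2$ be the difference between the first index of run $a$ and the last index of the preceding run. We bound the sum over the segments in between by (\ref{tb2}), and we drop the avoidance conditions between segments of one run.

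Fix the shapes of the segments in the runs. Given the root of its component, there are on average at most $Cm^2$ positions per non-root run, as one sees by following a spanning tree. For these runs we drop the exponential in (\ref{tb2}), so that each contributes a factor $C\rho n_a^{-1/2}$. We then sum over the positions of the roots, the latest first, and each sum is bounded. The weight of the $k$ contacts is thus at most
\begin{equation}\label{forest}
C\prod_{a\text{ not a root}}\rho\,n_a^{-1/2}\,.
\end{equation}
Summing over the indices gives $C\tau^p(\rho\sqrt\tau)^{v-p}\leq C\tau^{2p-v}$. In particular, all moments of $X$ are bounded.

{\it Neighboring contacts.} We claim that the chains in which two distinct contacts have an equal or adjacent index have weight $o(1)$. If the four indices form three runs, the weight is $O(1/\tau)$ by the above. Otherwise they form two runs of one or two segments each. The relative position of the runs then arises from a coincidence $(s,t,s',t')$ in which $s,s'$ or $t,t'$ belong to different segments. If $|s-s'|+|t-t'|<\sqrt m$, then $s$ or $t$ is within $\sqrt m$ of a junction, which leaves $O(m^{3/2})$ positions. The mean number of other coincidences is $o(m^2)$, by (\ref{coin}) and (\ref{wind}). So in this case (\ref{forest}) improves by a factor $o(1)$, and the claim follows. By the Schwarz inequality and the moment bounds, these chains do not contribute to the limit of any moment of $X$.

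{\it The main term.} In ${\bf E}[f\,X(X-1)\cdots(X-k+1)]$ we may now assume that all runs are single segments. Then (\ref{forest}) is at most $C\tau^{-2k}\prod(n_a/\tau)^{-1/2}$, which is an integrable majorant in the rescaled indices. Mark the $2k$ contact indices, the indices $0$ and $N$, and the indices of the segments on which $f$ depends. With an error that vanishes as $R\to\infty$, we may assume that marked indices are at least $\tau/R$ apart, that $|\zeta|\leq R\sqrt\tau$ between consecutive marked segments, and that marked segments have diameter at most $RL$. For the last point, note that (\ref{forest}) was derived uniformly in the shapes.

Now insert (\ref{tl}) between consecutive marked segments. The remainders contribute $o(1)$, by the same count of positions. The two end segments give the factors $(u,\phi)$ and $(\psi,u')$, and every other marked segment receives the law $\varpi$. Since $RL=o(\xi)$, the two segments of a contact have the same axial position as far as the Gaussian factors are concerned. Summing over them gives $\Gamma/\xi$ times the Brownian density for $B_{i/\tau}=B_{j/\tau}$. The sum over the indices is a Riemann sum, and $\tau^2\Gamma/\xi\to2$ turns the integral over $s<t$ into one over all of ${\cal D}$. By the usual moment formula for intersection local times,
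\[
{\bf E}_{u,u'}\big[f(Z)\,X(X-1)\cdots(X-k+1)\big]=(u,\phi)(\psi,u')\,E\big[f(B)H_{\cal D}^k\big]+o(1)
\]
for every $k\geq0$. Since $H_{\cal D}\leq T\sup_x\LL_T(x)$ has Gaussian tails, $Ee^{H_{\cal D}}<\infty$. The Bonferroni inequalities for the event $X=0$ complete the proof.
\end{proof}

\section{Upper Bounds}\label{sect:up}

Here we prove the upper bound in (\ref{second}) by constructing many self-avoiding walks. As in \cite{HHKweak}, we join pieces that are almost bridges and that hardly interact with their neighbors. We first show that such pieces carry the full free energy of the Edwards model. A prime on $f$ or $H_T$ means evaluation on the path $B_{T+\cdot}-B_T$.

\begin{lem}\label{bridge}
Let $\eta>0$. For all large $T$ there is a continuous $f:C[0,T]\to[0,1]$ that vanishes unless $B_T>2$ and $-1<B_t<B_T+1$ for all $t$, such that
\[
\beta:=E\big[fe^{-H_T}\big]>e^{-(a^*+\eta)T}\quad\text{and}\quad E\big[ff'\big(e^{-H_T-H_T'}-e^{-H_{2T}}\big)\big]<\beta^2/8\,.
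\]
\end{lem}

\begin{proof}
The constraint on the path is open, so by approximation in $L^1$ it suffices to find an indicator function. The path will consist of a start, a core and a finish.

For some $C_1$, there is positive probability that $B$ stays in $(-1,3)$ on $[0,1]$, ends above $2$, and has $H_1\leq C_1$. Choose $\delta<1$ with $C_1\delta^3\leq1/20$. The start begins with this event scaled to duration $\delta^2$. It continues with $p=\lceil\eps T\rceil$ pieces of unit duration. Relative to its initial point, each of these stays in $(-\delta,3)$, ends above $2$, and has intersection local time at most a suitable constant. The start has probability at least $e^{-C\eps T}$. Its intersection local time is at most $C\eps T$, since each point is covered by boundedly many pieces. The finish is the same event for the path $B_T-B_{T-t}$.

The core has duration $T'=T-2p-2\delta^2$. We require that its increment be at least $(b^*-\eps/2)T'$, that its range have length at most $(b^*+\eps/2)T'$, and that $H_{T'}\leq(a^*+1)T$. We claim that its Edwards weight is $e^{-a^*T'+o(T)}$. For the first condition alone, this follows from (\ref{edw}) by symmetry and Chebyshev's inequality. The third condition removes a negligible part. For the second, superadditivity of $H$ gives
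\[
E\big[e^{-H_{T'}+h|B_j-B_i|}\big]\leq e^{\Theta(h)T'+o(T)}
\]
for small $h>0$, uniformly in integers $0\leq i<j\leq T'$. Moreover, an oscillation of order $\eps T$ within a unit time has probability at most $e^{-c\eps^2T^2}$. Chebyshev's inequality now proves the claim.

By the triangle inequality for local times in $L^2(\R)$, adding start and finish increases $H$ by at most $C\sqrt\eps\,T$. This gives the bound on $\beta$ if $\eps$ is small. The whole path stays in $(-\delta,B_T+\delta)$. It visits $(-\delta,\delta]$ only up to time $\delta^2$, and $[B_T-\delta,B_T+\delta)$ only after time $T-\delta^2$. Hence $ff'=1$ implies $H_{2T}-H_T-H_T'\leq2C_1\delta^3\leq1/10$, by the Schwarz inequality.
\end{proof}

Fix such an integer $T$ and such an $f$. Consider chains made of a segment $\omega^0$ followed by $M$ blocks of $N=T\tau$ segments, such that the blocks together form a self-avoiding walk. Give each chain the weight $\nu\psi(\omega^0)(\lambda\mu^m)^{-MN}$ times a factor $f$ for each block. Let $\nu u_M(\omega)$ be the total weight of those whose last segment has class $\omega$, and let $w_M=(u_M,\phi)$. Thus $u_0=\psi$ and $w_0=1$, and we put $u_{-1}=0$.

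By the support property of $f$, block $M+1$ can meet no earlier block other than block $M$. Append a self-avoiding block $M+1$, and subtract the chains in which it has a contact with block $M$. In the subtracted term we ignore contacts between block $M$ and its predecessors. Lemma~\ref{poisson}, on $[0,T]$ and $[0,2T]$, gives
\begin{equation}\label{rec}
w_{M+1}\geq\beta w_M-\tfrac18\beta^2w_{M-1}-o(1)\big(\|u_M\|_\infty+\|u_{M-1}\|_\infty\big)\,,
\end{equation}
uniformly in $M$. Dropping all constraints in a block, we also get from (\ref{tb2}) and Lemma~\ref{poisson}, for $M\geq1$,
\begin{equation}\label{sup}
\|u_{M+1}\|_\infty\leq C\|u_M\|_1\leq C_2w_{M-1}+o(1)\|u_{M-1}\|_\infty\,.
\end{equation}
We may assume that $C_2$ also bounds $u_0$ and $u_1$. For large $L$, induction on (\ref{rec}) and (\ref{sup}) now shows that, for all $M$,
\[
w_M\geq\tfrac12\beta\,w_{M-1}\quad\text{and}\quad\|u_M\|_\infty\leq8C_2\beta^{-2}w_M\,.
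\]
Hence $(\beta/2)^M\leq w_M\leq C_L\,\widetilde\mu_L^{-MNm}c^L_{MNm}$, where here and below $C_L$ may depend on $L$ and $T$. Letting $M\to\infty$, we obtain
\[
\log(\widetilde\mu_L/\mu_L)\leq\frac{(a^*+\eta)T+\log2}{T\tau m}\,.
\]
Since $\tau m\sim\kappa_L^{-2/3}$, and since $\eta$ is arbitrarily small and $T$ arbitrarily large, this is the upper bound in (\ref{second}).

\section{Lower Bounds}\label{sect:low}

Take a self-avoiding walk of length $n$ in $\Lambda_L$. After an axial shift by at most one unit, it starts at an even site. Let $M=\lfloor n/((T+1)\tau m)\rfloor$. We cut the walk into $M$ blocks of $N=T\tau$ segments, separated by links of $\tau$ segments. The remaining steps contribute a factor $C_L$.

By (\ref{tb}) with $h=4L/\xi$, the remainder in (\ref{tl}) for $n=\tau+1$ is bounded by $C\tau^{-1/2}e^{-4L|\zeta|/\xi}$, as well as by $o(\tau^{-1/2})$. Taking the geometric mean, we find numbers $\eta_L\to0$, $\eta_L>0$, such that
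\begin{equation}\label{link}
t_{\tau+1}(\omega,\omega')\leq C\tau^{-1/2}e^{-2L|\zeta|/\xi}\,\big(\phi(\omega)+\eta_L\big)\big(\psi(\omega')+\eta_L\big)\,.
\end{equation}
Accordingly, let $\MM$ be the measure that gives a chain $(\omega^1,\dots,\omega^N)$ in $\overline S$ the weight
\[
\frac{2\nu}{L\sqrt\tau}\,\big(\psi(\omega^1)+\eta_L\big)\,(\lambda\mu^m)^{1-N}\,\big(\phi(\omega^N)+\eta_L\big)\,.
\]
Divide the axis into cells $[x\xi,(x+1)\xi)$, $x\in\Z$. Let block $k$ start in cell $x_k$ and end in cell $x_k+j_k$, and put $i_k=x_{k+1}-x_k-j_k$. We ignore all contacts that involve a link. By (\ref{link}), the number of walks with given cells is then at most
\begin{equation}\label{count}
C_L\,\widetilde\mu_L^{\,n}\,C^Me^{-2\sum_k|i_k|}\ \MM^{\otimes M}\big(\text{given cells; blocks self-avoiding and disjoint}\big)\,,
\end{equation}
where $C$ does not depend on $T$.

Let $Y_L(j)$ be the supremum over $x$ of the $\MM$-measure of the self-avoiding blocks from cell $x$ to cell $x+j$. A cell contains $O(L\sqrt\tau)$ translates of each class. Hence Lemma~\ref{poisson} and (\ref{tb}) give
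\begin{equation}\label{single}
\limsup_{L\to\infty}Y_L(j)\leq C\,E\big[e^{-H_T};\,|B_T-j|\leq2\big]\,,\qquad Y_L(j)\leq C_Te^{-2|j|}\,.
\end{equation}
Drop the disjointness in (\ref{count}) and sum over all $i_k$ and $j_k$. For large $L$ we obtain $c_n^L\leq C_L\widetilde\mu_L^{\,n}(C\,Ee^{-H_T})^M$, and so
\[
\log(\widetilde\mu_L/\mu_L)\geq\frac{-\log(C\,Ee^{-H_T})}{(T+1)\tau m}\,.
\]
Letting $L\to\infty$ and then $T\to\infty$ completes the proof of (\ref{second}).

Now $\log(\mu/\mu_L)=-m^{-1}\log\lambda+(a^*+o(1))\kappa_L^{2/3}$. For hard walls, $\log\lambda\to-\sigma^2e_0$ and $\kappa_L^{2/3}=o(L^{-2})$. In the periodic case, $m^{-1}\log\lambda=O(L^{2-d})=o(\kappa_L^{2/3})$. This proves Theorem~\ref{thm1}.

\section{Estimates on the Shape of the Walk}\label{sect:shape}

Most blocks have displacement close to $\pm b^*T\xi$. To determine the extension we must also exclude that the walk turns around and retraces its way. For this we retain the interaction between some pairs of distant blocks.

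Fix $0<\eps<b^*/4$. Call a block {\it regular} if $\big||j_k|-b^*T\big|\leq\eps T$. Two regular blocks {\it overlap} if the intervals between their first and last cells share a length of at least $\eps T$. Below, $o(T)$ refers to $T\to\infty$ at fixed $\eps$, and $L$ is large depending on $T$.

\begin{lem}\label{pair}
There is a $c_1=c_1(\eps)>0$ with the following property. For any prescribed cells of two overlapping regular blocks, the pairs of disjoint self-avoiding blocks with these cells have $\MM\otimes\MM$-measure at most $e^{-(2a^*+c_1)T+o(T)}$.
\end{lem}

\begin{proof}
Up to translation there are finitely many choices of the cells. We may put $\eta_L=0$, at a cost $o(1)$. The end of the first block and the start of the second are at most $CT\xi$ apart. By (\ref{tl}) with $n=T^2\tau+1$, the corresponding segments satisfy
\[
\tau^{-1/2}\phi(\omega)\psi(\omega')\leq CT\,t_n(\omega,\omega')+o(\tau^{-1/2})\,.
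\]
So we can join the blocks into a single chain of duration $2T+T^2$. We apply Lemma~\ref{poisson} to it, forbidding only contacts within and between the two blocks. The Brownian increment over the middle part has density at most $C/T$. The upper limit of our measure as $L\to\infty$ is therefore at most
\[
C\sup E\Big[\exp\Big(-H_T(B)-H_T(\widetilde B)-2\int\LL_T\widetilde\LL_T\Big);\ B\text{ and }\widetilde B\text{ cross }I\text{ by time }T\Big]\,.
\]
Here $B,\widetilde B$ are independent Brownian motions, $I$ is an interval of length $p=\lfloor\eps T/2\rfloor$, and the supremum is over starting points outside $I$.

Divide $I$ into $p$ unit intervals. For each of them, and each of the two motions, take the local time accumulated between the first visit to the nearer end and the first visit to the farther end. Let $X_i$ be the integral over the $i$-th interval of the product of these two local times. The $X_i$ are independent and identically distributed by the strong Markov property, and almost surely positive by the Ray--Knight theorem. Hence, for $\delta=\delta(\eps)$ small enough,
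\[
P\Big(\sum X_i\leq\delta p\Big)\leq\big(e\,Ee^{-X_1/\delta}\big)^p\leq e^{-(2a^*+1)T}\,.
\]
Outside this event, crossing implies $\int\LL_T\widetilde\LL_T\geq\delta p$. The expectation is thus at most $e^{-2\delta p}(Ee^{-H_T})^2+e^{-(2a^*+1)T}$.
\end{proof}

Irregular blocks are also costly. By (\ref{single}), (\ref{edw}) and Chebyshev's inequality, there is an $h=h(\eps)\in(0,1)$ such that, for large $T$,
\begin{equation}\label{irr}
\sum_{j:\ ||j|-b^*T|>\eps T}Y_L(j)\,e^{h(T+|j|)}\leq e^{-a^*T}\,.
\end{equation}
For each sequence of cells, choose a maximal family of pairs of overlapping regular blocks, with no block used twice. Let $p$ be the number of pairs, and let
\[
\Xi=\sum_k|i_k|+\sum_{k\text{ irregular}}(T+|j_k|)\,.
\]
In (\ref{count}) we keep the disjointness only within the chosen pairs, and multiply by $e^{h\Xi+c_1Tp}$. By Lemma~\ref{pair} and (\ref{single}), every regular block then contributes at most $e^{-a^*T+o(T)}$, whether it is paired or not. There are $O(T)$ regular values of $j_k$. Summing over all cells with the aid of (\ref{irr}), we find that the number of walks with $\Xi>\eps TM$ or $p>\eps M$ is at most
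\[
C_L\,\widetilde\mu_L^{\,n}\exp\Big(-M\big[(a^*+\eps\min\{h,c_1\})T-o(T)\big]\Big)\,.
\]
By (\ref{second}) and $c_n^L\geq\mu_L^n$, these walks have probability at most $\exp(-c\kappa_L^{2/3}n)$, provided that $T$, then $L$, and then $n$ are large.

Consider any other walk, and the sequence of cells $x_1,\,x_1+j_1,\,x_2,\dots,x_M+j_M$. Its total variation is at most $(b^*+2\eps)TM$. At least $(1-3\eps)M$ blocks are regular and unpaired. By maximality, their intervals have pairwise intersections shorter than $\eps T$. Hence the range of the sequence has length at least $(1-3\eps)(b^*-2\eps)TM$. The net displacement of any real sequence is at least twice the length of its range minus its total variation, and at most its total variation. Therefore
\[
|z_n|=\big(b^*+O(\eps)\big)TM\xi+O(C_L)\,.
\]
Since $\xi/(\tau m)\sim\sigma\kappa_L^{1/3}$, and since $\eps$ is arbitrarily small and $T$ arbitrarily large, this proves Theorem~\ref{thm2}(a).

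For part (b), Lemmas~\ref{spec} and~\ref{local}(c) together with (\ref{profile}) show that the average of $F(y/L)$ over a segment with law $\varpi$ has mean $\int F\Phi^2+o(1)$. By (\ref{tl}) and (\ref{tb2}), the classes of two segments that are far from each other and from the ends of a block are asymptotically independent with law $\varpi$. Call a block exceptional if its average of $F(y/L)$ differs from $\int F\Phi^2$ by more than $\eps$. By Chebyshev's inequality, the exceptional blocks starting in a given cell have $\MM$-measure $\delta_L\to0$, while all blocks starting there have measure at most $C$.

As in (\ref{count}), the number of walks with more than $\eps M$ exceptional blocks is therefore at most $C_L\widetilde\mu_L^{\,n}(C\delta_L^{\eps})^M$. By (\ref{second}), their probability is at most $\exp(-c\kappa_L^{2/3}n)$ for large $L$ and $n$. For all other walks the average of $F(y/L)$ is $\int F\Phi^2+O(\eps+1/T)$. This completes the proof of Theorem~\ref{thm2}.

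\end{document}
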